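# Witness Trees that Carry Flow: A Better-than-2 Approximation for Virtual Private Network Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Virtual Private Network design, one must reserve capacities that support every traffic matrix obeying given bounds on the outgoing and incoming traffic of the nodes. The best known approximation factor has been 2.80 since 2010. We give a 1.97-approximation. The analysis extends the witness trees used for Steiner Tree to witness trees that also carry flow.

## 1 Introduction

Networks are often built before their traffic is known. A standard model for this is the hose model [FST97, GKK+01], which specifies only how much each node may send and receive. We study its asymmetric version, together with a special case. In both problems we have a connected undirected graph $G$ with edge costs $c\ge0$ and shortest-path distances $d$.

**Virtual Private Network (VPN) problem.** We are given senders $S$ and receivers $R$, placed at vertices of $G$. Each terminal $t\in S\cup R$ has a bound $w_t>0$. We must choose an $s$-$r$ path $P_{sr}$ for every $s\in S$ and $r\in R$, and capacities $u_e$. Every traffic matrix whose row and column sums respect the bounds must fit in the capacities when routed along these paths. The cost is $\sum_e c_eu_e$, and its minimum is $\mathrm{OPT}$.

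**Single-Sink Rent-or-Buy (SROB) problem.** We are given a sink $o$ and clients $j$ with weights $w_j>0$. Each client sends $w_j$ units of flow to $o$. If $f_e$ is the total flow on $e$, the cost is $\sum_e c_e\min\{1,f_e\}$.

By symmetry and scaling, we assume in VPN that $w(S)=1$ and $\beta:=w(R)\ge1$. The instance is *balanced* if $\beta=1$. For randomized algorithms, costs and running times are in expectation.

**VPN and relation to Rent-or-Buy.** SROB is VPN with one sender, and it contains Steiner Tree. The factor for VPN went from 5.55 [GKR03] to 4.74 [EG05], 3.55 [EGOS07] and 2.80 [GR10, GRS11]. Factors $2$ for balanced instances [EGOS07] and $2+\varepsilon\beta$ in general [RS09] are also known. For SROB, the best published factor is 2.80 as well, obtained from [EGRS10] and [BGRS13]. To our knowledge, no factor below 2 has been published for VPN, even in the balanced case.

**Witness trees and relation to Steiner Tree.** A *witness tree* for a Steiner tree $T$ is a spanning tree $W$ on its terminals. Let $n_e$ count the edges of $W$ whose path in $T$ contains $e$. Byrka et al. [BGRS13] showed that iterative randomized rounding pays essentially at most $\sum_e c_eH_{n_e}$, where $H_n$ is the harmonic number. Goemans et al. [GORZ12] used this sum as a potential function. Hyatt-Denesik, Jabal Ameli and Sanità [HJS22], following [AHS22], treated the choice of $W$ as an optimization problem of its own. They improved approximation factors by fitting $W$ to the structure of an optimal solution.

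**Our results and techniques.** Our main result is the following.

**Theorem 1.** *There is a randomized 1.97-approximation algorithm for VPN.*

We carry the approach of [HJS22] over to problems with flow. Take an SROB instance and a vertex set $Z\ni o$. A *loaded witness tree* for $Z$ consists of:

- a tree $T$ with edge costs $c$, whose nodes are mapped to vertices of $G$ so that each edge costs at least the distance between the images of its ends;
- a tree $W$ on a subset of the nodes of $T$ whose image is $Z$;
- for each client $j$, a flow of value $w_j$ in $T$ from a node mapped to $j$ to nodes of $W$.

Define $n_e$ as above, and let $f_e$ be the total flow on $e$. We replace the harmonic number by
$$\Psi(n,f):=\int_0^1\frac{1-(1-q)^n(1-qf)^+}{q}\,dq .$$
Note that $\Psi(n,0)=H_n$, and that $\Psi(0,f)=f$ for $f\le1$.

**Theorem 2.** *For every $\delta>0$ there is a randomized polynomial-time algorithm with the following guarantee. Given an SROB instance with weights at most 1 and a set $Z\ni o$, its expected cost is at most*
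$$\sum_{e\in T}c_e\big((1+2\delta)\Psi(n_e,f_e)+2\delta f_e\big)$$
*for every loaded witness tree for $Z$.*

We choose $Z$ by random sampling, as in [GKR03]. We build $W$ by marking-and-contraction [BGRS13, HJS22], and route the flow along a traversal of the optimal tree, in the spirit of core detouring [EGRS10]. Earlier analyses pay separately for connecting the sample and for reaching it. The function $\Psi$ lets the two tasks share an edge.

**Theorem 3.** *There is a randomized 1.967-approximation algorithm for SROB.*

It is known that VPN reduces to SROB at a loss of a factor 2 [GRS11], which is too much for us. We show that the loss in the reduction and the loss in the SROB algorithm occur in different regions of the graph, so they do not multiply.

**Theorem 4.** *For $1\le\rho\le3$ and $\varepsilon>0$, a $\rho$-approximation for SROB yields a $(\max\{\rho,7/4\}+\varepsilon)$-approximation for VPN.*

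Theorems 3 and 4 imply Theorem 1. The running time is polynomial with a very large exponent. For balanced instances, one step of the proof gives a fast algorithm.

**Theorem 5.** *On balanced VPN instances, the best shortest-path tree is a $9/8$-approximation.*

## 2 Cores and ownership

We begin with two standard structural facts. For an edge set $F$, let $c_F$ and $d_F$ denote costs and distances after the edges of $F$ are given cost zero.

**Lemma 1.** *Any SROB flow, even a splittable one, can be turned in polynomial time into a flow on a tree of no larger cost. The cost of a flow on a tree equals $c(K)+\sum_jw_jc(P_j)$, where the* core *$K$ is a subtree containing $o$ and $P_j$ is a path from $j$ to $K$. Conversely, every connected subgraph $K\ni o$ gives a flow of cost at most $c(K)+\sum_jw_jd(j,K)$.*

*Proof.* Let $F=\{e:f_e\ge1\}$. The given flow costs at least $c(F)+\sum_jw_jd_F(j,o)$, and routing on a shortest-path tree for $c_F$ costs at most this amount. In a tree, flow grows towards $o$, so the edges with $f_e\ge1$ form a subtree containing $o$. For the converse, route each client to $K$ and then inside $K$. ∎

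Fix an optimal VPN solution. The next lemma and its consequence (1) follow [GRS11].

**Lemma 2.** *There are edge sets $E_t$, for $t\in S\cup R$, with $P_{sr}\subseteq E_s\cup E_r$ for all $s,r$, and $\sum_tw_tc(E_t)\le\mathrm{OPT}$.*

*Proof.* For each edge $e$, consider the bipartite graph of pairs $(s,r)$ with $e\in P_{sr}$. Its maximum fractional $w$-matching has value at most $u_e$. By the König–Egerváry theorem, it has a vertex cover of weight at most $u_e$. Put $e$ in $E_t$ for every $t$ in this cover. ∎

Let $\sigma_s$ be the SROB optimum with sink $s$ and clients $R$. The paths $P_{sr}$ show that $\sigma_s\le c(E_s)+\sum_rw_rc(E_r)$. Hence
$$\sum_{s\in S}w_s\sigma_s\le\mathrm{OPT}.\tag{1}$$

We also use *nets*. A $\xi$-net of a vertex set is a maximal subset with pairwise distances greater than $\xi$. If the set lies on a tree of cost $L$, a tour around the tree shows that the net has at most $2L/\xi+1$ vertices.

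## 3 Rounding with loaded witness trees

This section proves Theorem 2. We may assume that $1/\delta$ is an integer and $\delta\le1/2$.

### 3.1 The linear program

The algorithm maintains a contraction of $G$, the image of $Z$ in it, and a set of *active* clients. We keep the names $Z$, $o$ and $d$ in the current graph. With sums over active clients, let
$$\mathrm{res}:=\min\Big\{c(K)+\sum_jw_jd(j,K):K\text{ is a tree containing }Z\Big\}.$$

Let $k$ be a constant. A *configuration* $C=(B,z)$ is a set $B$ of at most $k$ vertices together with a vertex $z\in B\cap Z$. Let $\mathrm{st}(B)$ be the cost of a cheapest tree containing $B$. We add clients to the directed component relaxation of [BGRS13]:
$$\begin{aligned}\min\ &\sum_C\mathrm{st}(B)\,x_C+\sum_{j,C}w_jd(j,B)\,y_{jC}\\ \text{s.t. }&\sum_{C:\,B\cap Y\ne\emptyset,\ z\notin Y}x_C\ge1&&\text{for all }\emptyset\ne Y\subseteq Z\setminus\{o\},\\&\sum_Cy_{jC}=1&&\text{for all active }j,\\&0\le x_C\le1,\qquad 0\le y_{jC}\le x_C.\end{aligned}$$
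There are polynomially many variables, and the first family of constraints can be separated by minimum cuts. Let $\mathrm{LP}$ be the optimal value.

If $Z$ is partitioned into $p$ parts and $B$ meets $p(B)$ of them, then
$$\sum_Cx_C\,(p(B)-1)\ge p-1.\tag{2}$$
Indeed, sum the constraints of the parts not containing $o$. A configuration appears in at most $p(B)-1$ of them.

The next lemma is proved in Appendix A.

**Lemma 3.** *For $k$ large enough in terms of $\delta$, we have $\mathrm{LP}\le(1+2\delta)\,\mathrm{res}+2\delta\sum_jw_jd(j,Z)$.*

### 3.2 The algorithm

Initially all clients are active. While $|Z|>1$ or some client is active, do the following.

1. Solve the linear program. Let $M$ be the number of configurations.
2. Pick $C=(B,z)$ with probability $x_C/M$. With the remaining probability, skip the round.
3. Deactivate each active client $j$ with probability $y_{jC}/x_C$, and pay $w_jd(j,B)$ if it is deactivated.
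4. Buy a cheapest tree containing $B$, and contract it.

In each round, an active client is deactivated with probability exactly $1/M$. If $|Z|>1$, then $Z$ shrinks with probability at least $1/M$. So the expected number of rounds is polynomial.

Every bought tree meets $Z$, so in the end the bought edges form a connected subgraph containing $o$. Each client has paid at least its weight times its distance to this subgraph. By Lemma 1, the total payment bounds the cost of a solution.

### 3.3 Bounding the cost

The marginals of $\Psi$ are
$$D_1(n,f):=\Psi(n,f)-\Psi(n-1,f)=\int_0^1(1-q)^{n-1}(1-qf)^+dq\qquad(n\ge1),$$
$$D_2(n,f):=\frac{\partial\Psi}{\partial f}(n,f)=\int_0^1(1-q)^n\,\mathbf 1[qf<1]\,dq .$$
Both are nonincreasing in $n$ and in $f$. Therefore
$$\Psi(n,f)-\Psi(n-n',f-f')\ge n'D_1(n,f)+f'D_2(n,f)\tag{3}$$
for $0\le n'\le n$ and $0\le f'\le f$. Terms with $D_1$ are omitted when $n=0$. Integrating the derivative of $q\mapsto(1-q)^n(1-qf)^+$ gives
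$$nD_1(n,f)+fD_2(n,f)=\chi(n,f):=\begin{cases}1&n\ge1,\\ \min\{1,f\}&n=0.\end{cases}\tag{4}$$

*Proof of Theorem 2.* Fix a loaded witness tree. For the analysis, we maintain a subset $W'$ of the edges of $W$ that maps to a spanning tree of the current set $Z$. We compute $n_e$ from $W'$ and $f_e$ from the active clients. Let
$$\Phi:=\sum_ec_e\big((1+2\delta)\Psi(n_e,f_e)+2\delta f_e\big).$$
Initially, $\Phi$ is at most the bound in the theorem.

The edges with $n_e\ge1$ connect $Z$, and the flows bring the active clients to $Z$. Regard the vertices of $Z$ as additional clients of weight 1, apply Lemma 1, and add their paths to the core. This gives $\mathrm{res}\le\sum_ec_e\chi(n_e,f_e)$. Also, $\sum_jw_jd(j,Z)\le\sum_ec_ef_e$. By Lemma 3, the expected payment in a round is
$$\frac{\mathrm{LP}}M\le\frac1M\sum_ec_e\big((1+2\delta)\chi(n_e,f_e)+2\delta f_e\big).\tag{5}$$

To update $W'$, price each of its edges at the sum of $c_eD_1(n_e,f_e)$ along its path in $T$. After the contraction, keep a spanning tree of minimum price.

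Let $p_\lambda$ be the number of components into which the edges of price at most $\lambda$ divide $Z$. The price of $W'$ is $\int_0^\infty(p_\lambda-1)\,d\lambda$. If $B$ meets $p_\lambda(B)$ of these components, contracting $B$ lowers the price by at least $\int_0^\infty(p_\lambda(B)-1)\,d\lambda$. By (2), the expected price of the discarded edges is therefore at least
$$\frac1M\sum_ec_en_eD_1(n_e,f_e).$$
Moreover, each $f_e$ drops by $f_e/M$ in expectation.

By (3) and (4), the expected decrease of $\Phi$ is at least the right side of (5). Since $\Phi\ge0$, summing over the rounds proves the theorem. ∎

## 4 Improved approximation for Rent-or-Buy

We now prove Theorem 3 by exhibiting a cheap loaded witness tree.

### 4.1 Preprocessing

Replace each $w_j$ by $\min\{1,w_j\}$. This does not change the cost of any flow on a tree. Set $\alpha:=0.45$. The algorithm puts $o$ in $Z$, adds each client $j$ independently with probability $1-e^{-\alpha w_j}$, and applies Theorem 2.

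Let $K^*$ be the core of an optimal solution, and let $d_j:=d(j,K^*)$. The optimum is $c(K^*)+\sum_jw_jd_j$. Using edges of cost zero, turn $K^*$ into a binary tree whose root is $o$ and has one child, and in which each client $j$ has its own leaf $v_j$ at distance $d_j$ from $j$.

Take these leaves in depth-first order, and give them consecutive intervals $I_j\subset\mathbb R$ of length $\alpha w_j$. Draw a Poisson process of rate 1 on all of $\mathbb R$. We may assume that $j$ is sampled exactly when $I_j$ contains a point. The points in $\bigcup_jI_j$ are called *leaders*.

To obtain $T$, hang the following leaves from each $v_j$: one *source* for $j$, and one leaf for each leader in $I_j$. Each is mapped to $j$ and attached by its own edge of cost $d_j$. Add edges of cost zero to keep the tree binary.

### 4.2 Computing the witness tree and the flow

**The tree $W$.** Each inner node other than the root that has a leader below it marks one child edge. It chooses uniformly among the child edges that have a leader below them. Discard the edges with no leader below them, and contract the marked edges. The remaining edges form a tree $W$ on the leaders and the root.

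Suppose that $e$ has a leader below it. Walk upwards from the lower end of $e$ for as long as the edges are marked. Then $n_e-1$ is the number of nodes reached that had two choices. So, conditioned on the Poisson process, $\Pr[n_e>i]\le2^{-i}$, and
$$\mathbb E[(1-q)^{n_e}]\ge\sum_{i\ge1}2^{-i}(1-q)^i=\frac{1-q}{1+q}.$$
For $0<\tau\le1$ we have $(1-qf)^+\ge(1-qf)\mathbf 1[q\le\tau]$. Hence, for fixed $f$,
$$\mathbb E\,\Psi(n_e,f)\le\ln\frac{(1+\tau)^2}{\tau}+f\,\big(2\ln(1+\tau)-\tau\big).$$
Taking $\tau=1$ and $\tau=0.275$ gives
$$\mathbb E\,\Psi\Big(n_e,\frac z{2\alpha}\Big)\le h(z):=\min\{1.387+0.43z,\ 1.777+0.235z\}.\tag{6}$$
Equivalently, $h(z)=1.387+0.43z-0.195(z-2)^+$.

**The flow.** The *cell* of a Poisson point is the set of reals closest to it. The source of $j$ supplies $w_j$. Each leader demands $1/\alpha$ times the length of its cell. The root supplies or absorbs the difference. These values determine a net flow on $T$. Decompose it into paths, and discard the paths that start at the root. What remains sends every client to nodes of $W$, and it does not depend on the marking.

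### 4.3 Key Lemma

Let $Y$ and $Y'$ be independent, each a sum of two independent exponentials of mean 1. Their density is $ue^{-u}$, and $\mathbb E(Y-u)^+=(2+u)e^{-u}$ for $u\ge0$. Define $m(u):=\mathbb E\,h(|Y-u|)$. Appendix B proves the following inequality.

**Lemma 4.** *For all $a\ge0$,*
$$e^{-a}\,\Psi(0,a/\alpha)+ae^{-a}m(a)\le\int_a^\infty ue^{-u}m(u)\,du .$$

**Lemma 5.** *Every edge $e$ of $K^*$ satisfies $\mathbb E\,\Psi(n_e,f_e)\le1.9661$ and $\mathbb Ef_e\le6$.*

*Proof.* The clients below $e$ occupy an interval $I$, of length $a$ say. With probability $e^{-a}$ it contains no point, and then $n_e=0$ and $f_e=a/\alpha$.

Otherwise, let $u$ be the total length of the parts of $I$ before its first point and after its last point. Then $u=a$ with probability $ae^{-a}$, and $u$ has density $ue^{-u}$ on $(0,a)$. The two distances from the ends of $I$ outwards to the next points have a sum distributed as $Y$, independently of the points in $I$.

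The cells of the points in $I$ have total length $a+(Y-u)/2$. Thus $f_e\le|Y-u|/(2\alpha)$. By (6) and Lemma 4,
$$\mathbb E\,\Psi(n_e,f_e)\le e^{-a}\Psi(0,a/\alpha)+ae^{-a}m(a)+\int_0^aue^{-u}m(u)\,du\le\mathbb E\,h(|Y-Y'|).$$
The density of $|Y-Y'|$ is $(1+z)e^{-z}/2$. So the right side equals
$$1.387+0.43\cdot\tfrac32-0.195\cdot\tfrac52e^{-2}<1.9661 .$$
Finally, $\mathbb Ef_e\le ae^{-a}/\alpha+\mathbb E(Y+Y')/(2\alpha)<6$. ∎

### 4.4 Bounding the total cost

The edge above the source of $j$ has $n_e=0$ and $f_e=w_j$. It contributes $w_jd_j$ to $\sum_ec_e\Psi(n_e,f_e)$.

The interval $I_j$ contains $\alpha w_j$ leaders in expectation. Given a leader at any position, its cell has length distributed as $Y/2$. By (6), the edges above these leaders contribute in expectation at most
$$\alpha w_jd_j\,\mathbb E\,h(Y)=0.45\,(2.247-0.78e^{-2})\,w_jd_j<0.9637\,w_jd_j .$$
The two kinds of edges together contribute at most $2w_jd_j$ to $\mathbb E\sum_ec_ef_e$.

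With Lemma 5 and Theorem 2, the approximation factor is at most $1.9661(1+2\delta)+12\delta$. For small $\delta$ this is below 1.967, with room to round the sampling probabilities to rationals. This proves Theorem 3. ∎

## 5 Improved approximation for VPN

This section proves Theorems 4 and 5. Consider the SROB instance whose clients are all of $S\cup R$ and whose sink may be any vertex. Write $\mathrm{rob}(c)$ for its optimum under costs $c$.

A solution with core $K$ and paths $P_t$ gives a VPN solution of no larger cost. Indeed, route $(s,r)$ inside $P_s\cup K\cup P_r$. An edge of $K$ then carries at most $w(S)=1$, and any other edge $e$ carries at most $\sum_{t:\,e\in P_t}w_t$.

### 5.1 Preprocessing

The case $\mathrm{OPT}=0$ is trivial. By trying all powers of two in a range of polynomial size, we may assume that we know $L$ with $\mathrm{OPT}\le L\le2\,\mathrm{OPT}$. Fix $\delta\le1/10$ with $1/\delta$ an integer, and set
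$$\theta:=\frac\delta{10}\Big(\frac\delta6\Big)^{1/\delta}.$$

A vertex is *crowded* if the terminals within distance $\theta L$ of it weigh at least $1+1/\theta$. The receivers among them weigh at least $1/\theta$. Hence, for a crowded vertex $x$ and any vertex set $K$,
$$d(x,K)\le\theta L+\theta\sum_{r\in R:\ d(r,x)\le\theta L}w_r\,d(r,K).\tag{7}$$
The same holds if the distances to $K$ are measured with any $d_F$.

Let $\varphi(v)$ be the distance from $v$ to the nearest crowded vertex, or $\infty$ if there is none. Put $U:=\{v:\varphi(v)\le\delta L\}$. Define $\hat c_e:=\rho c_e$ if both ends of $e$ lie in $U$, and $\hat c_e:=c_e$ otherwise.

### 5.2 Paying the factor $\rho$ only inside $U$

SROB has an approximation scheme when the total weight is bounded [EGRS10]. We use the same kind of enumeration away from the crowded vertices, and call the $\rho$-approximation near them.

**Lemma 6.** *If $\mathrm{rob}(\hat c)\le4L$, we can find in polynomial time an SROB solution for $S\cup R$ whose expected $c$-cost is at most $\mathrm{rob}(\hat c)+57\delta L$.*

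*Proof.* Let $K$ and $(P_t)$ be the core and paths of an optimal solution for $\hat c$.

*The terminals at uncrowded vertices have bounded weight.* Terminals with $c(P_t)>\theta L/4$ weigh at most $16/\theta$. A $(\theta L/4)$-net of $K$ divides the others into at most $32/\theta+1$ groups of diameter at most $\theta L$. A group containing a terminal at an uncrowded vertex weighs less than $1+1/\theta$. So the total weight at uncrowded vertices is at most a constant $\omega=\omega(\delta)$.

If no vertex is crowded, guess a $(\delta L/\omega)$-net of $K$, which has constant size, and use a cheapest tree containing it as the core. This loses at most $\delta L$. From now on, assume that some vertex is crowded.

*Choosing a scale.* Let $a_i:=5\theta L(6/\delta)^i$ for $0\le i\le1/\delta$. The last of these values is $\delta L/2$. An edge *crosses* $\lambda$ if exactly one of its ends has $\varphi\le\lambda$. Let $\nu(\lambda)$ count the edges of $K$ that cross $\lambda$. Since $\varphi$ is 1-Lipschitz, $\int\nu\le c(K)\le4L$.

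Call the larger $\varphi$-value of its ends the *height* of an edge. By averaging, some window $[a_i,a_{i+1})$ has two properties. The integral of $\nu$ over it is at most $8\delta L$, and the edges of $K$ with height in it cost at most $8\delta L$.

Put $a:=a_i$ and $b:=a/\delta\le\delta L/12$. Choose $\lambda_1\in[a,2a]$ and $\lambda_2\in[4b,5b]$ with $\nu(\lambda_1),\nu(\lambda_2)\le8\delta L/a$.

*The guess.* Let $K_{\rm in}$ be the subgraph of $K$ induced by the vertices with $\varphi\le\lambda_2$. Let $K_{\rm out}$ consist of the edges of $K$ with height above $\lambda_1$. By the choice of the window,
$$\hat c(K_{\rm in})+c(K_{\rm out})\le\hat c(K)+8\delta L.\tag{8}$$
By (7), $K$ comes within $5\theta L\le a$ of every crowded vertex. So each component of $K_{\rm out}$ contains an edge crossing $\lambda_1$.

The *portals* are the lower ends of the edges of $K$ crossing $\lambda_1$ or $\lambda_2$, together with a $(\delta L/\omega)$-net of $\{v\in K:\varphi(v)>\lambda_1\}$. Their number is bounded by a constant. By enumeration, we guess $i$, the portals, and their partition by components of $K_{\rm out}$. Let $F$ be the union of cheapest trees on the parts. Then $c(F)\le c(K_{\rm out})$.

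*The algorithm.* Call a terminal *inner* if it has $\varphi\le b$. Run the $\rho$-approximation on the inner terminals with costs $c_F$, trying every sink. Let $K'$ be the resulting core and $A$ its total cost. Join each tree of $F$ to $K'$ by a $c_F$-shortest path. The final core $H$ is the union of $F$, $K'$ and these paths. We return the best solution over all guesses.

*The cost $A$.* An inner terminal $t$ has $d(t,K)\le2b$, so its nearest vertex of $K$ lies in $K_{\rm in}$. We claim that $\rho\,d(t,K)\le\hat c(P_t)$. This is clear if $P_t$ stays in $U$. Otherwise, $c(P_t)\ge\delta L-b\ge11b\ge2\rho b$.

The graph $K_{\rm in}\cup F$ connects all vertices of $K_{\rm in}$. This is because a path of $K$ that leaves $K_{\rm in}$ and returns does so at two portals of one component of $K_{\rm out}$. Since $K_{\rm in}$ lies in $U$,
$$\mathbb EA\le\hat c(K_{\rm in})+\sum_{t\text{ inner}}w_t\hat c(P_t)\le4L.\tag{9}$$
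The amount $A$ pays for $K'\setminus F$. It also pays for the inner terminals, since $d(t,H)\le d_F(t,K')$.

*The remaining costs.* Let $\Delta:=\theta L+\theta A$, so that $\mathbb E\Delta\le a$. By (7), every crowded vertex is within $d_F$-distance $\Delta$ of $K'$. There are at most $\nu(\lambda_1)$ trees in $F$, and each has a portal with $\varphi\le2a$. So the joining paths cost at most $3a\,\nu(\lambda_1)\le24\delta L$ in expectation.

Now let $t$ be a terminal that is not inner, and let $P_t$ end at $v$.

- If $\varphi(v)>\lambda_1$, then $d(t,H)\le c(P_t)+\delta L/\omega$. These losses total at most $\delta L$.
- Otherwise $c(P_t)\ge b-2a\ge b/2$, and $\mathbb E\,d(t,H)\le c(P_t)+3a\le(1+6\delta)c(P_t)$. These losses total at most $24\delta L$.

Adding these bounds to (8) and (9) proves the lemma. ∎

It remains to bound $\mathrm{rob}(\hat c)$. We distinguish two cases.

### 5.3 Nearly balanced instances

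In the *symmetric* VPN problem, all pairs of terminals may communicate, and $w_t$ bounds the total traffic at $t$. Goyal, Olver and Shepherd [GOS13] proved that this problem has an optimal solution that is a tree. By [FST97, GKK+01], its optimum is therefore $\min_v\sum_tw_td(t,v)$. We reduce to this theorem by a parity argument, which is inspired by the use of $T$-joins in [GOS13].

**Lemma 7.** *If $\beta\le3$, then $\mathrm{rob}(c)\le\frac53\mathrm{OPT}$. If $\beta=1$, then $\min_v\sum_tw_td(t,v)\le\frac98\mathrm{OPT}$.*

*Proof.* Using Lemma 2, split $P_{sr}$ into $A_{sr}:=P_{sr}\cap E_s$ and $B_{sr}:=P_{sr}\setminus E_s\subseteq E_r$. Pick a sender $s^*$ and a receiver $r^*$ independently, with probabilities proportional to their weights. Define
$$J_r:=P_{s^*r}\triangle A_{s^*r^*}\subseteq B_{s^*r}\cup(A_{s^*r}\triangle A_{s^*r^*}),$$
$$J_s:=P_{sr^*}\triangle B_{s^*r^*}\subseteq A_{sr^*}\cup(B_{sr^*}\triangle B_{s^*r^*}).$$
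Let $X$ be the symmetric difference of $\{s^*\}$ and the set of odd-degree vertices of $A_{s^*r^*}$. For every terminal $t$, the odd-degree vertices of $J_t$ are $X\triangle\{t\}$. Hence $J_t\cup J_{t'}$ connects $t$ and $t'$ for all terminals $t,t'$.

It follows that $g_e:=\sum_{t:\,e\in J_t}w_t$ is a feasible capacity vector for the symmetric problem. Apply the theorem above with costs $c_F$, where $F=\{e:g_e\ge1\}$. This gives
$$\mathrm{rob}(c)\le c(F)+\min_v\sum_tw_td_F(t,v)\le\sum_ec_e\min\{1,g_e\}.$$

We bound the expectation using the subadditivity of $\min\{1,\cdot\}$.

- For $e\in E_s$, let $p$ be the fraction of receiver weight with $e\in A_{sr}$. The pair $(s,e)$ contributes at most $w_sc_e$ times
$$p+p\min\{1,\beta(1-p)\}+(1-p)\min\{1,\beta p\}\le1+p\min\{1,3(1-p)\}\le\tfrac53 .$$
- For $e\in E_r$, let $p$ be the sender weight with $e\in B_{sr}$. The pair $(r,e)$ contributes at most $w_rc_e$ times $p+2p(1-p)/\beta\le\frac98$.

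This proves the first claim. For $\beta=1$, apply the theorem with costs $c$. Each pair $(t,e)$ contributes at most $(3p-2p^2)\,w_tc_e\le\frac98w_tc_e$ to $\mathbb E\sum_ec_eg_e$. ∎

The shortest-path tree rooted at $v$ costs at most $\sum_tw_td(t,v)$ as a VPN solution. So Theorem 5 follows.

### 5.4 Unbalanced instances

**Lemma 8.** *If $\beta\ge3$, then $\mathrm{rob}(\hat c)\le\max\{\rho,7/4\}\,\mathrm{OPT}+9\delta L$.*

*Proof.* For each sender $s$, let $T_s$ be a tree attaining $\sigma_s$. Choose a vertex $m_s$ such that each component of $T_s-m_s$ has receiver weight at most $\beta/2$. Let $Q_s$ be the $s$-$m_s$ path in $T_s$. For $e\in T_s$, let $x_e$ be the receiver weight on the side of $e$ not containing $m_s$.

An edge of $Q_s$ contributes $c_e$ to $\sigma_s$, since $\beta/2\ge1$. Any other edge contributes $c_e\min\{1,x_e\}$. Let $K_s$ be the subtree formed by $m_s$ and the edges with $x_e\ge1$. Then $\sum_rw_rd(r,K_s)\le\sigma_s$.

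*A distribution on the receivers.* Order the receivers by the vertex at which their path from $s$ leaves $Q_s$, starting from $s$. Let $\mu_s$ spread probability $1/3$ evenly over the first unit of weight, splitting one receiver if necessary. It spreads $2/3$ evenly over the rest. As $\beta\ge3$, we have $\mu_s(r)\le w_r/3$.

Let $\pi_e$ be the probability that $e$ lies on the path of $T_s$ from $s$ to a receiver drawn from $\mu_s$.

- If $e\in Q_s$, the receivers on the side of $s$ form a prefix of the order. So $\pi_e\le1-\min\{1,x_e\}/3$.
- If $e\notin Q_s$, then $\pi_e\le x_e/3$. If also $x_e\ge1$, then $\pi_e\le\frac13+\frac23\cdot\frac{x_e-1}{\beta-1}\le\frac23$.

*The flow.* Pick $s^*$ with probability $w_{s^*}$, and use $m_{s^*}$ as the sink. The receivers follow $T_{s^*}$. Each sender $s$ sends a $\mu_s(r)$-fraction of its weight to $r$ along $T_s$, and from there to the sink along $T_{s^*}$.

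There is one exception. As soon as flow from a sender is at a vertex of $U$, it takes a shortest path to $K_{s^*}$ instead. From there it uses edges that are already paid in full. By (7), these detours have total $\hat c$-cost at most $3(\delta L+\theta L+\theta\sigma_{s^*})$. By (1), this is at most $9\delta L$ in expectation.

*The other costs.* We charge these to the pairs $(s,e)$ with $e\in T_s$. If both ends of $e$ lie in $U$, only receivers use it. Its expected charge is then $\rho\,w_sc_e\min\{1,x_e\}$.

Otherwise, note that the senders add at most $w_r/3$ to the flow leaving each receiver $r$. So the expected charge is at most
$$w_sc_e\big(\min\{1,4x_e/3\}+\pi_e\big).$$
For $e\in Q_s$, the bracket is at most $7/4$, with the worst case at $x_e=3/4$. For $e\notin Q_s$, it is at most $\frac53\min\{1,x_e\}$.

The charges therefore sum to at most $\max\{\rho,7/4\}\sum_sw_s\sigma_s$. Now apply (1) and Lemma 1. ∎

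### 5.5 Combining the bounds

If $\beta\le3$, no vertex is crowded, so $\hat c=c$ and Lemma 7 applies. Otherwise Lemma 8 applies. In both cases,
$$\mathrm{rob}(\hat c)\le\max\{\rho,7/4\}\,\mathrm{OPT}+9\delta L\le4L .$$
Lemma 6 then gives a VPN solution of expected cost at most $(\max\{\rho,7/4\}+132\delta)\,\mathrm{OPT}$. This proves Theorem 4, and with it Theorem 1. ∎

## A Proof of Lemma 3

We adapt the decomposition of Borchers and Du [BD97] so that each piece also has bounded client weight. Let $K$ attain $\mathrm{res}$, and put $\ell:=1/\delta$. Using edges of cost zero, make $K$ a rooted binary tree with a leaf for each vertex of $Z$. Also add a leaf for each active client, placed at its nearest vertex of $K$.

**Anchors.** Divide the clients, in depth-first order, into blocks of weight in $[\ell,\ell+1)$ and one last lighter block. In each full block, choose the client $j$ minimizing $d(j,K)+d(j,Z)$. Below its leaf, attach a new leaf representing a vertex of $Z$, by an edge of at most that cost. The new tree $K^+$ satisfies
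$$c(K^+)\le c(K)+\delta\sum_jw_j\big(d(j,K)+d(j,Z)\big).$$
Leaves representing vertices of $Z$ are called *anchors*.

**Pieces.** A node is *branching* if both of its child subtrees contain anchors. For such a node $v$, let $\Pi(v)$ be the path from $v$ to the leftmost anchor of its right subtree. These paths are edge-disjoint. Indeed, going upwards from any edge of $\Pi(v)$, the first right child edge of a branching node that we meet is that of $v$.

Group the branching nodes by their number of branching ancestors modulo $\ell$. For one group, the paths $\Pi(v)$ cost at most $\delta c(K^+)$ in total. Split $K^+$ at the nodes of this group into edge-disjoint pieces.

The *exits* of a piece are its anchors and the split nodes at its bottom. Each piece has between $1$ and $2^\ell$ exits. Extend each piece by $\Pi(v)$ for every split node $v$ at its bottom. By induction from the bottom, the anchor sets of the extended pieces form a connected hypergraph on $Z$.

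The exits of a piece divide its unchosen clients into at most $2^\ell+1$ intervals of the depth-first order. No such interval contains a full block, so each meets at most two blocks. The piece has at most $2^\ell$ chosen clients. Its client weight is therefore at most $\gamma:=(2^\ell+1)(2\ell+3)$.

**Configurations.** For a piece $P$, let $B$ consist of the anchors of its extension and a $(\delta c(P)/\gamma)$-net of its client leaves. If $c(P)=0$, a single vertex serves as the net. Then $|B|\le k:=2^\ell+2\gamma\ell+1$, and $\mathrm{st}(B)$ is at most the cost of the extended piece. Assigning the clients of $P$ to $B$ costs at most $\delta c(P)$ more than assigning them to $K$.

Let $z$ be an anchor in $B$ closest to $o$ in the hypergraph, and set $x_{(B,z)}=1$. To verify the constraint for a set $Y$, take the vertex of $Y$ closest to $o$ in the hypergraph. The first hyperedge on its shortest path to $o$ has its vertex $z$ outside $Y$.

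So the solution is feasible, and its cost is at most
$$(1+2\delta)\,c(K^+)+\sum_jw_jd(j,K)\le(1+2\delta)\,\mathrm{res}+2\delta\sum_jw_jd(j,Z).\qquad∎$$

## B Proof of Lemma 4

We must show that $\Psi(0,a/\alpha)\le\Lambda(a)$, where
$$\Lambda(a):=e^a\int_a^\infty ue^{-u}m(u)\,du-a\,m(a).$$
From $\mathbb EY=2$ and the formula for $\mathbb E(Y-u)^+$, we get
$$m(u)=1.387+0.43\big(u-2+2(2+u)e^{-u}\big)-0.195\Big((4+u)e^{-u-2}+\mathbf 1[u\ge2]\big(u-4+ue^{2-u}\big)\Big).$$
Integrating term by term gives
$$\Lambda(a)=\begin{cases}1.387+0.86a-e^{-a}p_1(a)-0.24375\,e^{a-2}&a\le2,\\ 1.777+0.47a-e^{-a}p_2(a)&a\ge2,\end{cases}$$
where
$$p_1(a):=0.43\big(a^2+a-\tfrac32\big)-0.195e^{-2}\big(\tfrac12a^2+\tfrac32a-\tfrac54\big)\approx0.4168a^2+0.3904a-0.6120,$$
$$p_2(a):=p_1(a)-0.195e^2\big(\tfrac12a^2-\tfrac12a-\tfrac14\big)\approx-0.3036a^2+1.1108a-0.2518.$$

For $0<\kappa\le1$, splitting the integral that defines $\Psi$ at $q=\kappa$ gives
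$$\Psi(0,f)\le\kappa f+\ln(1/\kappa).\tag{10}$$

**Case $a\le2$.** The concave quadratic $p_1'-p_1$ is positive at $0$ and at $2$. So $e^{-a}p_1(a)$ increases on $[0,2]$, and it is at most $e^{-2}p_1(2)<0.25$. By convexity, $e^{a-2}\le0.136+0.433a$. Hence $\Lambda(a)\ge1.1+0.75a$. Taking $\kappa=0.75\alpha$ in (10) gives $\Psi(0,a/\alpha)\le1.09+0.75a$.

**Case $a\ge2$.** Here $p_2$ is decreasing and $p_2(2)<0.76$, so $e^{-a}p_2(a)<0.11$. Hence $\Lambda(a)\ge1.66+0.47a$. Taking $\kappa=0.47\alpha$ in (10) gives $\Psi(0,a/\alpha)\le1.56+0.47a$. ∎
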